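\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\qed}{\hfill q.e.d.\medskip}

\begin{document}
\title{{\bf CANONICAL K\"{A}HLER-EINSTEIN MEASURES ON FIBER SPACES AND FOLIATIONS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that twisted K\"ahler-Einstein volume forms vary log-plurisubharmonically on the fibers of any proper holomorphic map of complex manifolds. The twist is a $\Q$-line bundle with an arbitrary semipositively curved singular metric, and no K\"ahler hypothesis is made. This contains Tsuji's theorem on LC pairs and a conjecture of Cao, Guenancia and P\u{a}un.

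We then prove the same statement on the leaves of a singular holomorphic foliation of any rank, when the manifold is Stein, or when it is projective and the adjoint bundle of the foliation is nef. Regular foliations on projective manifolds are treated without nefness. These are higher rank versions of Brunella's theorem on the leafwise Poincar\'e metric. The proof uses a dynamical system of Bergman kernels with an obstacle.
\end{abstract}
\tableofcontents

\section{Introduction}

In \cite{Ts}, H. Tsuji attached a canonical measure to an LC (log canonical) pair of log general type, as an increasing limit of K\"ahler-Einstein volume forms of KLT pairs. The main theorem there says that, on a projective family of such pairs, these measures define a semipositively curved singular metric on the relative log canonical bundle.

For canonically polarized manifolds this goes back to \cite{Sch,Ts1}. Relatively K\"ahler adjoint classes were treated in \cite{Pa,Gu}, and pseudoconvex domains in \cite{Ts2,Ch}. Cao, Guenancia and P\u{a}un \cite{CGP} considered big adjoint bundles twisted by a singular metric. They pointed out that the Bergman kernel method needs regularity of the twist, proved semipositivity when its Lelong numbers vanish, and conjectured it in general. Recently Li, P\u{a}un, Wang and Zhou \cite{LPWZ} settled the case of big classes twisted by a K\"ahler form, using the K\"ahler minimal model program. Liu and Wan \cite{LW} extended their argument to KLT boundaries with relative simple normal crossings.

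A fiber space is a very special foliation. Brunella \cite{Br1,Br2} proved that the leafwise Poincar\'e metric of a foliation by curves on a compact K\"ahler manifold varies plurisubharmonically. Cao and P\u{a}un \cite{CP} stress that this theorem is available only in rank one. We know of no earlier counterpart for transcendental leaves of higher dimension.

This article has two aims. The first is to remove from Tsuji's theorem every hypothesis on the map other than properness, and every hypothesis on the singularities of the boundary. The second is to replace fibers by leaves.

Two devices are used. First, the domain of existence of a local first integral is Stein, so that Berndtsson's positivity theorem applies to the leaves of any foliation. Second, we place an obstacle under the dynamical system of Bergman kernels. The obstacle takes care of the singular locus, and the asymptotics of Bergman kernels are then needed only at good points. No finite generation theorem is used.

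Section 2 constructs canonical measures and compares them with the known ones. Section 3 deals with Bergman kernels along leaves, and Section 4 with the dynamical system. The variation theorems are proved in Section 5.

\bigskip\noindent{\bf Notations}
\begin{itemize}
\item A singular metric on a $\Q$-line bundle is written $e^{-\vp}$, and $\vp$ is its {\em weight}. A psh (plurisubharmonic) weight is not identically $-\infty$. Lebesgue measure is $d\lambda$, and $T_{abc}$ is the absolutely continuous part of a current $T$.
\item A {\em foliation} of rank $r\geq1$ on a connected complex manifold $X$ is a saturated involutive subsheaf $\F\subset T_X$ of rank $r$. We put $K_\F=\det\F^*$. The regular locus $X^\circ$ has complement of codimension at least $2$, so psh weights on $X^\circ$ extend to $X$. {\em Leaves} are taken in $X^\circ$.
\item A {\em flow box} is a chart $\B\times\Delta\ni(z,t)$, relatively compact in a larger one, with plaques $\B\times\{t\}$. Here $\B\subset\C^r$ is the unit ball. On it we trivialize $K_\F$ by $dz_1\wedge\dots\wedge dz_r$.
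\item A property holds for {\em almost every leaf} if the exceptional plaques form a null set in every flow box. Holonomy is generated by countably many biholomorphisms. Hence the leaves through a null set of plaques form a null set, and almost every leaf has trivial holonomy.
\end{itemize}

\subsection{Canonical measures}

Let $M$ be a connected complex manifold of dimension $r$, and let $L$ be a $\Q$-line bundle on $M$ with a psh weight $\vp_L$.

\begin{definition}\label{def}
A psh weight $u$ on $K_M+L$ is a {\bf subsolution} if
\[
\det\big(u_{i\bar j}\big)_{abc}\geq e^{u-\vp_L}\quad\mbox{almost everywhere}.
\]
The {\bf canonical potential} $\vp_M$ is the supremum of all subsolutions. The {\bf canonical measure} is the volume form $e^{\vp_M-\vp_L}$.
\end{definition}

We put $\vp_M=-\infty$ if there is no subsolution, and also if the twist, restricted from a larger manifold, is identically $-\infty$ on $M$. Proposition \ref{ident} shows that the definition recovers the singular K\"ahler-Einstein volume forms of \cite{BEGZ,BG,CGP}, the measure of \cite{Ts} on an LC pair, and the Poincar\'e metric of a curve.

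\subsection{Variation on fiber spaces}

\begin{theorem}\label{fib}
Let $f:X\to Y$ be a proper surjective holomorphic map of connected complex manifolds, with connected fibers of positive dimension. Let $L$ be a $\Q$-line bundle on $X$ with a psh weight $\vp_L$. Then there is a weight $\Phi$ on $K_{X/Y}+L$ over all of $X$, psh or identically $-\infty$, such that $\Phi|_{X_y}$ is the canonical potential of $(X_y,\vp_L|_{X_y})$ for almost every $y\in Y$.
\end{theorem}

The main theorem of \cite{Ts} is the case where $f$ is projective and $\vp_L=\log|\sigma_D|^2$ for a boundary $D$ which is LC of log general type on general fibers. With Proposition \ref{ident}(2) we also obtain:

\begin{corollary}
The conjecture of Cao, Guenancia and P\u{a}un \cite{CGP} holds: the fiberwise K\"ahler-Einstein metrics twisted by $(L,\vp_L)$ define a semipositively curved metric on $K_{X/Y}+L$, which extends across the singular fibers.
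\end{corollary}

Consequently Theorem B of \cite{CGP}, on the positivity of the relative Song-Tian current in intermediate Kodaira dimension, is unconditional. It may be possible to reach this corollary by combining \cite{LW} with the reduction in \cite{CGP}. Theorem \ref{fib} needs neither the finite generation nor the integrability assumed in the conjecture.

\subsection{Variation on foliations}

Our main result is the following.

\begin{theorem}\label{fol}
Let $\F$ be a foliation of any rank on $X$, and let $L$ be a $\Q$-line bundle with a psh weight $\vp_L$. Assume one of the following:
\begin{enumerate}
\item[(a)] $X$ is Stein;
\item[(b)] $X$ is projective and $K_\F+L$ is nef;
\item[(c)] $X$ is projective, $\F$ is regular, $L$ is a line bundle and $\vp_L$ is locally bounded.
\end{enumerate}
Then there is a weight $\Phi$ on $K_\F+L$, psh or identically $-\infty$, whose restriction to almost every leaf is the canonical potential of that leaf. In case (c) this holds on every leaf.
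\end{theorem}

In (a) and (b) the singularities of $\F$ and of $\vp_L$ are arbitrary. The case $L=0$ is allowed throughout.

\begin{corollary}\label{pic}
The conclusion of Theorem \ref{fol} holds for every $\F$ and every $(L,\vp_L)$ on a projective manifold of Picard number one, in particular on $\PP^n$.
\end{corollary}

\subsection{A criterion for semipositivity}

Both theorems come from one criterion. We call a connected locally closed submanifold $X\subset\PP^k$ {\bf admissible} if it has a smooth psh exhaustion function and $X\setminus H$ is Stein for every hyperplane $H$. Projective manifolds and Stein manifolds have admissible embeddings. So do manifolds projective over a ball, by the Segre map. We put $A=\mathcal O(1)$, denote the Fubini-Study weight by $\vp_A$, and put $\omega=\ddb\vp_A$ and
\[
\Lambda=K_\F+L.
\]

\begin{definition}
A subsolution $u$ on a leaf $M$ is {\bf dominated} if, for every rational $\ep>0$ and every compact $Q\subset X$, there is a psh weight $\psi$ on $\Lambda+\ep A$ over $X$ with $u+\ep\vp_A\leq\psi$ on $M\cap Q$.
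\end{definition}

\begin{theorem}\label{crit}
Let $\F$ be any foliation on an admissible manifold $X$, and let $L$ be a $\Q$-line bundle with a psh weight $\vp_L$. There is a weight $\Phi$ on $\Lambda$, psh or identically $-\infty$, such that on every leaf $M$:
\begin{enumerate}
\item[(1)] $\Phi|_M$ is a subsolution or is identically $-\infty$;
\item[(2)] $\Phi|_M\geq u$ for every dominated subsolution $u$ on $M$.
\end{enumerate}
\end{theorem}

Thus the conclusion of Theorem \ref{fol} holds on an admissible manifold if and only if the subsolutions on almost every leaf are dominated. We have not been able to prove domination for a singular foliation on a projective manifold when $\Lambda$ is not nef. In that case we prove it only for subsolutions of bounded density, with $L$ a line bundle (Lemma \ref{tower}). Nor do we treat the transcendental twists of \cite{LPWZ,LW}.

\section{Existence of canonical measures}

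For a positive definite hermitian matrix $a$, put $\Delta_au=\sum a_{i\bar j}u_{i\bar j}$. We identify the weight $u-\vp_L$ with the volume form $2^re^{u-\vp_L}d\lambda$.

\begin{lemma}\label{lin}
For a psh weight $u$ on $K_M+L$ the following are equivalent.
\begin{enumerate}
\item[(1)] $u$ is a subsolution.
\item[(2)] In every chart and for every constant $a>0$, in the sense of distributions,
\begin{equation}\label{S}
\Delta_au\geq u-\vp_L+r+\log\det a.
\end{equation}
\item[(3)] The non-pluripolar product satisfies $\langle(\ddb u)^r\rangle/r!\geq e^{u-\vp_L}$.
\end{enumerate}
\end{lemma}
{\em Proof}. The singular part of $\ddb u$ is positive, and
\[
\log\det h=\inf_{a>0}\big(\mathrm{tr}(ah)-r-\log\det a\big)\qquad(h\geq0).
\]
So (1) and (2) are equivalent.

Let $w$ be bounded and psh, and let $g\geq0$ be integrable. By \cite{GLZ}, $(\ddb w)^r/r!\geq2^rg\,d\lambda$ holds if and only if $\Delta_aw\geq r(g\det a)^{1/r}$ for all $a$. We apply this to
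\[
w=\chi(u),\qquad g={\bf 1}_{\{u>-k\}}\min(e^{u-\vp_L},k),
\]
where $\chi$ is smooth, convex, nondecreasing, bounded below, and equal to the identity on $[-k,\infty)$. Mollification gives Kato's inequality $\Delta_a\chi(u)\geq\chi'(u)(\Delta_au)_{abc}$. On $\{u>-k\}$ the Monge-Amp\`ere measure of $w$ is the non-pluripolar product of $u$. Letting $k\to\infty$ gives the equivalence of (1) and (3). \qed

The inequality (\ref{S}) is affine in the pair $(u,\vp_L)$. It is therefore preserved by convex combinations, convolutions and $L^1_{loc}$-limits of such pairs. On $\B$ we put
\[
P=-(r+1)\log(1-|z|^2)+r\log(r+1),
\]
so that $P\geq0$ and $\det(P_{i\bar j})=e^P$.

\begin{lemma}\label{schwarz}
If $u$ is a subsolution near $\overline\B$ and $\vp_L\leq0$, then $u\leq P$ on $\B$.
\end{lemma}
{\em Proof}. By (\ref{S}), a mollification $u_\delta\geq u$ satisfies $\det((u_\delta)_{i\bar j})\geq e^{u_\delta}$. At a maximum point of $u_\delta-P$ this gives $e^{u_\delta}\leq\det(P_{i\bar j})=e^P$. \qed

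We call a psh weight $\Phi$ on $\Lambda$ a {\bf subsolution along $\F$} if (\ref{S}) holds in every flow box, as an inequality of distributions in $(z,t)$. Here $\Delta_a$ acts on $z$.

\begin{lemma}\label{restr}
The restriction of a subsolution along $\F$ to any leaf is a subsolution or is identically $-\infty$.
\end{lemma}
{\em Proof}. Average $\Phi$ and $\vp_L$ in $t$ over small balls centered at $t_0$. The averages satisfy (\ref{S}) on $\B$ and decrease to $\Phi(\cdot,t_0)$ and $\vp_L(\cdot,t_0)$. Suppose $\Phi(\cdot,t_0)\not\equiv-\infty$. Then (\ref{S}) bounds the averages of $\vp_L$ from below as distributions. So both families converge in $L^1_{loc}$, and (\ref{S}) passes to the limit. \qed

\begin{proposition}\label{ident}
\begin{enumerate}
\item[(1)] If $M$ has a subsolution, then $\vp_M$ is a subsolution. It solves $(\ddb\vp_M)^r/r!=e^{\vp_M-\vp_L}$ wherever $\vp_M$ and $\vp_L$ are locally bounded.
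\item[(2)] Let $M$ be compact K\"ahler and $K_M+L$ big. If $\vp$ has full Monge-Amp\`ere mass and $\langle(\ddb\vp)^r\rangle/r!=e^{\vp-\vp_L}$, then $\vp=\vp_M$.
\item[(3)] Let $(M,D)$ be a smooth projective LC pair of log general type. The canonical measure of $(M,sD)$ increases to that of $(M,D)$ as the rational number $s$ increases to $1$.
\item[(4)] If $M$ is a hyperbolic curve and $L=0$, the canonical measure is the Poincar\'e area form.
\end{enumerate}
\end{proposition}
{\em Proof}. (1) By Kato's inequality and (\ref{S}), the maximum of two subsolutions is a subsolution. By Lemma \ref{schwarz} and Choquet's lemma, the upper semicontinuous regularization of $\vp_M$ is an $L^1_{loc}$-limit of subsolutions. It is therefore a subsolution, and equals $\vp_M$.

Take a small ball near which both weights are bounded. Solve the equation there with continuous boundary values decreasing to $\vp_M$ \cite{Ce}. By the comparison principle the solutions decrease to a solution $w\geq\vp_M$. Extended by $\vp_M$ outside the ball, $w$ is a subsolution. Hence $w=\vp_M$.

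(2) By Lemma \ref{lin}, $\vp$ is a subsolution. If $u$ is another one, the comparison principle \cite[Corollary 2.3]{BEGZ} gives
\[
\int_{\{\vp<u\}}e^{u-\vp_L}\leq\int_{\{\vp<u\}}e^{\vp-\vp_L}<\infty.
\]
So $u\leq\vp$ almost everywhere, and hence everywhere.

(3) Adding $(s'-s)\log|\sigma_D|^2$ turns a subsolution for $sD$ into one for $s'D$, $s'>s$, with the same measure. So the measures increase, and are bounded by that of $(M,D)$. Let $u_0$ be the K\"ahler-Einstein potential of a KLT pair $(M,s_0D)$ of log general type, and let $u$ be the canonical potential of $(M,D)$. By (\ref{S}), $(1-\eta)u+\eta u_0$ is a subsolution for $(1-\eta+\eta s_0)D$. Its measure tends to that of $u$ almost everywhere as $\eta\to0$.

(4) Pull back to the disc, and apply Lemma \ref{schwarz} on smaller discs. \qed

\section{Bergman kernels along the leaves}

In this section $X$ is admissible. The norm of a holomorphic form of top degree is normalized to be $\int|f|^2e^{-w}d\lambda$ in coordinates. We use the following results.

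\begin{theorem}\label{OT}
Let $Y$ be a Stein manifold.
\begin{enumerate}
\item[(1)] {\rm \cite{OT}} Let $w$ be psh, and let $s$ be holomorphic with $ds\neq0$ on $Y_0=\{s=0\}$. For each holomorphic form $f$ of top degree on $Y_0$ with finite norm, there is a holomorphic form $F$ on $Y$, equal to $f\wedge ds$ along $Y_0$, with
\[
\int_Y|F|^2e^{-w}(1+|s|^2)^{-2}\leq C\int_{Y_0}|f|^2e^{-w}.
\]
The constant $C$ is absolute.
\item[(2)] {\rm \cite{Bl,GZ}} If moreover $|s|<1$, one can achieve $\int_Y|F|^2e^{-w}\leq\pi\int_{Y_0}|f|^2e^{-w}$.
\item[(3)] {\rm \cite{De1}} Let $w$ be a weight on a line bundle with $\ddb w\geq\theta\geq0$, where $\theta$ is continuous. Let $\alpha$ be a $\bar\partial$-closed $(\dim Y,1)$-form with values in this bundle. Then $\bar\partial g=\alpha$ has a solution with $\int|g|^2e^{-w}\leq\int|\alpha|_\theta^2e^{-w}$, if the right side is finite.
\end{enumerate}
\end{theorem}

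The complement of a hypersurface in a Stein manifold is Stein. Holomorphic forms of finite norm extend across analytic sets, since psh weights are locally bounded above. We may therefore remove hypersurfaces freely, for instance to trivialize a line bundle.

\subsection{Stein tubes}

Let $x\in X^\circ$, and let $X'$ be a connected Stein open neighborhood of $x$ which is either $X$ itself or the complement of a hyperplane. Let $t$ be the transverse coordinate of a flow box at $x$, with values in $\C^q$. Let $\pi:W\to X'$ be the connected component of the \'etal\'e space of $\mathcal O_{X'}^{\oplus q}$ which contains the germ $t_x$. The tautological map $W\to\C^q$ is again denoted by $t$. Let $W_{reg}$ be the set where $dt$ has rank $q$.

For foliations by curves, Stein covering tubes go back to Ilyashenko \cite{Il}; see also \cite{Br2}.

\begin{lemma}\label{tube}
$W$ is Stein, and $\pi(W_{reg})\subset X^\circ$. For $p\in W_{reg}$, the component through $p$ of the fiber of $t|_{W_{reg}}$ is the part over $X'$ of the holonomy cover of the leaf through $\pi(p)$.
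\end{lemma}
{\em Proof}. A Riemann domain over a Stein manifold has an envelope of holomorphy, which is a Stein Riemann domain over the same manifold \cite{Ro}. The map $t$ extends to the envelope of $W$. By the maximality of $W$, this envelope is $W$.

By the identity theorem $dt$ annihilates $\pi^*\F$. On $W_{reg}$ the saturated sheaves $\pi^*\F$ and $\ker dt$ have the same rank, so they coincide, and $\pi^*\F$ is regular there.

In a flow box, a submersive germ of first integral is a biholomorphic germ in the transverse coordinate. It therefore continues along the whole plaque, and so along every path in the leaf $M$. Two paths with the same endpoints give the same germ exactly when they have the same holonomy. Finally, $M\cap X'$ is the complement of a proper analytic subset of $M$. So it is connected, and its fundamental group surjects onto that of $M$. \qed

Choose a holomorphic function on $W$ which vanishes on $W\setminus W_{reg}$ but not at $t_x$. The complement $W'$ of its zero set is Stein, and $t:W'\to\C^q$ is a submersion. In particular:
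\begin{equation}\label{steinleaf}
\mbox{the holonomy cover of a leaf is Stein outside a proper analytic subset,}
\end{equation}
and this subset can be chosen to avoid a given point.

\subsection{Positivity and a lower bound}

Let $G$ be a line bundle on $X$ with a psh weight $w$. For $x\in X^\circ$, choose a point $\tilde x$ above $x$ in the holonomy cover $\tilde M$ of its leaf, and put
\[
\K(w)(x)=\sup\Big\{|f(\tilde x)|^2\ ;\ f\in H^0(\tilde M,K_{\tilde M}+G),\ \int_{\tilde M}|f|^2e^{-w}\leq1\Big\}.
\]
This does not depend on $\tilde x$, and $\log\K(w)$ is a weight on $K_\F+G$. It is nondecreasing in $w$, and $\K(w+c)=e^c\K(w)$ for constants $c$. It is at most the Bergman kernel of any plaque through $x$. The same definition applies to a weight given on one leaf only.

The next theorem carries the theorem of Berndtsson \cite{Be,BP} over to foliations. We follow the argument of Guan and Zhou \cite{GZ}.

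\begin{theorem}\label{psh}
$\log\K(w)$ is psh on $X^\circ$, or identically $-\infty$.
\end{theorem}
{\em Proof}. Fix $x\in X^\circ$. By Lemma \ref{tube}, near $x$ the function $\K(w)$ is the fiberwise Bergman kernel of $t:W'\to\C^q$. After removing a hypersurface we may assume that $\pi^*G$ is trivial.

Let $p_j\to p$ in $W'$, and let $f_j$ be extremal forms of norm at most one on the fibers through $p_j$. They are locally uniformly bounded. So a subsequence converges in all flow boxes to a holomorphic form on the fiber through $p$. This form has norm at most one, by Fatou's lemma and the upper semicontinuity of $w$. Hence $\K(w)$ is upper semicontinuous.

Let $\gamma$ be a holomorphic map from a neighborhood of the closed unit disc into a flow box, with $\K(w)(\gamma(0))>0$. The set $\{(\zeta,p)\,;\,|\zeta|<1,\ t(p)=t(\gamma(\zeta))\}$ is a Stein manifold on which $\zeta$ is a submersion. By Theorem \ref{OT}(2), the extremal form at $\gamma(0)$ extends to a holomorphic family $F_\zeta$ with $\int\|F_\zeta\|^2d\lambda\leq\pi$. Integrating over the disc, we obtain
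\begin{align*}
\log\K(w)(\gamma(0))&\leq\frac1\pi\int\log|F_\zeta(\gamma(\zeta))|^2\,d\lambda\\
&\leq\frac1\pi\int\log\K(w)(\gamma(\zeta))\,d\lambda+\frac1\pi\int\log\|F_\zeta\|^2d\lambda.
\end{align*}
The last term is at most $0$ by Jensen's inequality. \qed

Let $\nu=\log\det((\vp_A)_{i\bar j})$, the derivatives being taken along the leaves. It is a smooth weight on $K_\F$ over $X^\circ$.

\begin{lemma}\label{point}
There is $c_r>0$, depending only on $r$, such that every psh weight $w$ on $G|_M$, for any leaf $M$, satisfies
\[
\K(w+2r\vp_A)\geq c_r\,e^{w+2r\vp_A+\nu}\quad\mbox{on }M.
\]
\end{lemma}
{\em Proof}. Fix $x\in M$. Choose unitary homogeneous coordinates with $x=[1:0:\dots:0]$, such that the affine coordinates $z_1,\dots,z_r$ restrict to orthonormal coordinates on $T_xM$. By (\ref{steinleaf}), after removing analytic sets which avoid $\tilde x$, we may assume that $\tilde M$ is Stein, that $G$ is trivial, and that $z=(z_1,\dots,z_r)$ is a local biholomorphism on $\tilde M$.

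Start from the function on $\{z=0\}$ which is $1$ at $\tilde x$ and $0$ elsewhere. Apply Theorem \ref{OT}(1) $r$ times. We obtain a form $F$, equal to $dz_1\wedge\dots\wedge dz_r$ at $\tilde x$, with
\[
\int|F|^2e^{-w}\prod_i(1+|z_i|^2)^{-2}\leq C^re^{-w(x)}.
\]
In this affine chart $\prod_i(1+|z_i|^2)^{-2}\geq e^{-2r\vp_A}$ and $\vp_A(x)=\nu(x)=0$. The lemma follows. \qed

The following is a form of Demailly's approximation theorem \cite{De2}.

\begin{lemma}\label{approx}
Let $\psi$ be a psh weight on a $\Q$-line bundle $G$ over $X$. Let $X'\Subset X$ be open and let $\ep>0$ be rational. There is a psh weight $\psi'$ on $G+\ep A$ over $X'$ such that $e^{\psi'}$ is continuous with analytic zero set, and
\[
\psi'-\ep\vp_A\geq\psi,\qquad\|\psi'-\ep\vp_A-\psi\|_{L^1(X')}<\ep.
\]
\end{lemma}
{\em Proof}. Use the foliation $T_X$, of rank $n=\dim X$. Choose $b$ such that $b\vp_A-\nu$ is psh on $X'$. For large divisible $k$ put
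\[
\psi'=\frac1k\Big(\log\frac{\K(k\psi+2n\vp_A)}{c_n}+b\vp_A-\nu\Big)+\Big(\ep-\frac{2n+b}{k}\Big)\vp_A.
\]
The lower bound is Lemma \ref{point}. By the mean value inequality, $\psi'-\ep\vp_A$ is at most the supremum of $\psi$ on balls of radius $\delta$, plus $C_\delta/k$. This gives the $L^1$ estimate for $\delta$ small and $k$ large. \qed

\section{Dynamical systems of Bergman kernels}

We keep the notation of Theorem \ref{crit}.

\begin{proposition}\label{key}
Let $S$ be a psh weight on $\Lambda$. Let $\Omega\subset X^\circ$ be an open set on which $S$ and $\vp_L$ are finite and continuous and $\ddb S$ dominates a K\"ahler form. There is a weight $\Phi$, which is a subsolution along $\F$ or identically $-\infty$, with the following property.

Let $M$ be a leaf and $v$ a psh weight on $\Lambda|_{M\cap\Omega}$. Assume:
\begin{enumerate}
\item[(i)] for each flow box in $\Omega$ there is $c>0$ such that, on all its plaques lying in $M$ and for all $a>0$,
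\[
\Delta_av-c\,\mathrm{tr}\,a\geq v-\vp_L+r+\log\det a;
\]
\item[(ii)] for each constant $C$, the set $\{v\geq S-C\}$ is relatively compact in $\Omega$.
\end{enumerate}
Then $v\leq\Phi$ on $M\cap\Omega$.
\end{proposition}

The proof occupies this section. Approximation of K\"ahler-Einstein metrics by iterated Bergman kernels is due to Tsuji \cite{Ts1,Ts}. Iterations at a fixed level $N$ were studied by Berman \cite{Ber}. We identify the limit by the method of Barles and Souganidis \cite{BS}; viscosity methods for complex Monge-Amp\`ere equations were developed in \cite{EGZ}.

\subsection{The dynamical system with an obstacle}

Let $N\geq2$ be such that $NL$ is a line bundle. For a psh weight $\vp$ on $\Lambda$ put
\[
T_N\vp=\frac1N\log\Big(\Big(\frac\pi N\Big)^r\K\big((N-1)\vp+\vp_L\big)\Big).
\]
By Theorem \ref{psh}, this is a psh weight on $\Lambda$ or is identically $-\infty$. The operator $T_N$ is monotone.

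Consider a flow box, and cho}ose the frame of $L$ so that $\vp_L\leq0$ and $S\leq0$ on it. Put $\alpha=(N-1)(r+1)$. The Bergman kernel of $\B$ for the weight $(N-1)P$ is
\[
(r+1)^{r(N-1)}\pi^{-r}(\alpha+1)\cdots(\alpha+r)(1-|z|^2)^{-N(r+1)}\leq(N/\pi)^re^{NP}.
\]
Hence, on the box and for every constant $m$,
\begin{equation}\label{disc}
\vp\leq P+m\ \Longrightarrow\ T_N\vp\leq P+(1-1/N)m.
\end{equation}

Fix an integer $\ell\geq0$. Let $\mathcal E$ be the set of psh weights $\vp$ with $\vp\leq\max(S-\ell,T_N\vp)$. It contains $S-\ell$. For $\vp\in\mathcal E$ the number $m=\sup(\vp-P)$, taken over the box, is finite. If $m>0$, then (\ref{disc}) gives $m\leq(1-1/N)m$, which is absurd. So $\vp\leq P$.

Let $V=V_{N,\ell}$ be the regularized upper envelope of $\mathcal E$, and put $V'=\max(S-\ell,T_NV)$. Every element of $\mathcal E$ is at most $V'$, and $V'$ is psh. So $V\leq V'$. By monotonicity $V'\in\mathcal E$, and so $V'\leq V$. Thus at every point of $X^\circ$
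\begin{equation}\label{fix}
V_{N,\ell}=\max(S-\ell,\,T_NV_{N,\ell}),
\end{equation}
and $S-\ell\leq V_{N,\ell}\leq P$ in each flow box.

Choose a sequence $N\to\infty$ along which, for every $\ell$, $V_{N,\ell}$ converges in $L^1_{loc}(X^\circ)$ and almost everywhere to a psh weight $V_\ell$. These weights decrease with $\ell$. We define
\[
\Phi=\lim_{\ell\to\infty}V_\ell.
\]

\subsection{The upper estimate}

\begin{lemma}
If $\Phi\not\equiv-\infty$, then $\Phi$ is a subsolution along $\F$.
\end{lemma}
{\em Proof}. Let $\gamma$ be a smooth compactly supported probability density on $\C^r$, invariant under $\zeta\mapsto e^{\sqrt{-1}\theta}\zeta$. Put
\[
\gamma_N(\zeta)=N^r\gamma(\sqrt N\zeta),\quad a_{i\bar j}=\int\zeta_i\bar\zeta_j\gamma\,d\lambda,\quad\kappa=r\log\pi+\int\gamma\log\gamma\,d\lambda.
\]
Convolutions are taken in the variable $z$ of a flow box. Write $V=V_{N,\ell}$ and $w=(N-1)V+\vp_L$. If $f$ is a holomorphic form of norm one, the mean value inequality and Jensen's inequality give
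\[
\log|f|^2\leq(\log|f|^2)*\gamma_N\leq w*\gamma_N+\int\gamma_N\log\gamma_N\,d\lambda.
\]
The last integral equals $r\log N+\int\gamma\log\gamma\,d\lambda$. Where $V>S-\ell$ we have $V=T_NV$, and hence
\[
(N-1)(V*\gamma_N-V)\geq V-\vp_L*\gamma_N-\kappa.
\]
The left side is nonnegative almost everywhere, since $V$ is psh. Therefore
\[
(N-1)(V*\gamma_N-V)\geq{\bf 1}_{\{V>S-\ell\}}\,(V-\vp_L*\gamma_N-\kappa)^+.
\]

For a test function $\eta$, Taylor's formula and the invariance of $\gamma$ show that $(N-1)(\eta*\gamma_N-\eta)\to\Delta_a\eta$ uniformly. So the left side tends to $\Delta_aV_\ell$ as a distribution. By Fatou's lemma,
\[
\Delta_aV_\ell\geq{\bf 1}_{\{V_\ell>S-\ell\}}(V_\ell-\vp_L-\kappa)^+.
\]
At a point where $\Phi>-\infty$ we have $V_\ell>S-\ell$ for all large $\ell$. A second use of Fatou's lemma gives $\Delta_a\Phi\geq\Phi-\vp_L-\kappa$.

Finally let $\gamma$ tend to the Gaussian density with prescribed second moments $a$. For this density $\kappa=-r-\log\det a$, and we obtain (\ref{S}). \qed

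\subsection{The lower estimate}

Fix $\ell$ and write $V_N=V_{N,\ell}$. On $\Omega$ put
\[
V_*(x)=\liminf_{N\to\infty,\ y\to x}V_N(y).
\]
This weight is finite and lower semicontinuous, and $V_*\geq S-\ell$.

\begin{lemma}\label{super}
In a flow box in $\Omega$, let $q(z)$ be smooth and strictly psh near $z_0$. If $V_*(\cdot,0)-q$ has a local minimum at $z_0$, then
\[
\log\det(q_{i\bar j})(z_0)\leq(V_*-\vp_L)(z_0,0).
\]
\end{lemma}
{\em Proof}. We add a constant to $q$ and subtract $|z-z_0|^4$. We may then assume that the minimum is $0$, and that it is strict on a small closed ball $B_0$ centered at $z_0$.

Along a subsequence, choose points tending to $(z_0,0)$ at which $V_N$ tends to $V_*(z_0,0)$. Let $t_N$ be their transverse coordinates. We work on the plaque $t=t_N$. Put $m_N=\inf_{B_0}(V_N-q)$, and choose $z_N\in B_0$ with
\begin{equation}\label{touch}
V_N(z_N)\leq q(z_N)+m_N+N^{-2}.
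\end{equation}
Since the minimum is strict, $z_N\to z_0$ and $m_N\to0$.

Let $h_N$ be the holomorphic polynomial of degree at most $2$ such that $q-\mathrm{Re}\,h_N$ is the Levi form of $q$ at $z_N$, up to $O(|z-z_N|^3)$. If $B_0$ is small enough, then $q-\mathrm{Re}\,h_N\geq c_1|z-z_N|^2$ on $B_0$ for large $N$, with $c_1>0$ fixed. Let $\chi$ be a cutoff function in $B_0$, equal to $1$ near $z_0$. Put
\[
f=\chi\,e^{(N-1)(h_N+m_N)/2}.
\]
We regard $f$ as a smooth section of $N\Lambda$ on the holonomy cover of the leaf, supported in one lift of the plaque. Since $V_N\geq q+m_N$ on $B_0$, Laplace's method gives
\begin{equation}\label{peak}
\int|f|^2e^{-(N-1)V_N-\vp_L}\leq(1+o(1))\Big(\frac\pi N\Big)^r\frac{e^{-\vp_L(z_0,0)}}{\det(q_{i\bar j})(z_0)}.
\end{equation}

We correct $f$ with the weight
\[
w=(N-1-k)V_N+kS+\vp_L+r\chi\log|z-z_N|^2.
\]
Since $S$ is strictly psh on the box, we can choose $k$, independently of $N$, so that $w$ is psh and $\ddb w\geq\ddb|z|^2$ on $B_0$. On the support of $\bar\partial\chi$, the weights $S$, $\vp_L$ and $q+m_N$ are bounded, and $|z-z_N|$ is bounded below. There we have
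\[
|\bar\partial f|^2e^{-w}\leq Ce^{-(N-1)(q-\mathrm{Re}\,h_N)}\leq Ce^{-c_2N}
\]
for some $c_2>0$. By (\ref{steinleaf}) and Theorem \ref{OT}(3), there is $g$ such that $f-g$ is holomorphic and $\int|g|^2e^{-w}\leq Ce^{-c_2N}$. The logarithmic pole forces $g(z_N)=0$. Since $S\leq V_N+\ell$, we have $(N-1)V_N+\vp_L\geq w-k\ell$. So $f-g$ also satisfies (\ref{peak}).

Now (\ref{fix}) and the definition of $T_N$ give
\[
NV_N(z_N)\geq(N-1)\big(q(z_N)+m_N\big)+\vp_L(z_0,0)+\log\det(q_{i\bar j})(z_0)-o(1).
\]
We combine this with (\ref{touch}) and let $N\to\infty$. The lemma follows, because $q(z_0)=V_*(z_0,0)$. \qed

\noindent{\em End of the proof of Proposition \ref{key}}. Let $v$ satisfy (i) and (ii). For $x\in\Omega$, let $v^*(x)$ be the upper limit of $v(y)$ as $y\in M\cap\Omega$ tends to $x$ in $X$. We put $v^*=-\infty$ off the closure of $M$. By Lemma \ref{schwarz}, $v^*$ is locally bounded above. It is upper semicontinuous.

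Suppose that $m=\sup_\Omega(v^*-V_*)>0$. By (ii) and the inequality $V_*\geq S-\ell$, the supremum is attained at a point $x_0\in\Omega$. Take a flow box in $\Omega$ centered at $x_0$, and points $(z_j,t_j)\in M$ tending to $x_0$ with $v(z_j,t_j)\to v^*(x_0)$.

A subsequence of the psh functions $v(\cdot,t_j)$ converges in $L^1_{loc}(\B)$ to a psh function $v_\infty\leq v^*(\cdot,0)$. By Hartogs' lemma $v_\infty(0)=v^*(x_0)$. Since $\vp_L$ is continuous, $v_\infty$ satisfies the inequality in (i) with the twist $\vp_L(\cdot,0)$. From now on we work on the plaque $t=0$, where $v_\infty-V_*$ has the maximum $m$ at $z=0$.

Let $\rho_\delta$ be a radial mollifier, and put $q_\delta=v_\infty*\rho_\delta-c|z|^2$. By (i), $q_\delta$ is strictly psh and
\[
\log\det((q_\delta)_{i\bar j})\geq v_\infty*\rho_\delta-\vp_L*\rho_\delta.
\]
Let $z_\delta$ maximize $q_\delta-V_*$ on $\{|z|\leq1/2\}$. The maximum is at least $m$. As $\delta\downarrow0$, these upper semicontinuous functions decrease to $v_\infty-c|z|^2-V_*$, whose only maximum point is $0$. So $z_\delta\to0$, and Lemma \ref{super} applies at $z_\delta$. It gives
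\[
m\leq(v_\infty*\rho_\delta-V_*)(z_\delta)\leq(\vp_L*\rho_\delta-\vp_L)(z_\delta).
\]
The right side tends to $0$, a contradiction.

Thus $v\leq V_*$ on $M\cap\Omega$. By Hartogs' lemma, $V_*\leq\limsup_NV_{N,\ell}\leq V_\ell$ at every point. Since $\ell$ is arbitrary, $v\leq\Phi$. \qed

\section{Variation of canonical measures}

\subsection{Proof of Theorem \ref{crit}}

If no leaf carries a dominated subsolution, we take $\Phi\equiv-\infty$. So assume that some leaf does.

Let $\rho$ be a smooth psh exhaustion of $X$, with $\rho=0$ if $X$ is compact. Let $X_j$ be the component of $\{\rho<j\}$ containing a fixed base point. It is admissible. Fix a large $j$ and put $\ep=1/j$.

Let $U$ be the regularized upper envelope of the psh weights on $\Lambda+\ep A$ over $X_{j+2}$ which lie below a fixed smooth weight defined on $X$. Every dominated subsolution $u$ on a leaf $M$ satisfies
\begin{equation}\label{dom}
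u+\ep\vp_A\leq U+\mathrm{const}\quad\mbox{on }M\cap X_{j+2}.
\end{equation}
Apply Lemma \ref{approx} on $X_{j+2}$ to $\vp_L$ and to $U$. We obtain weights $\vp'$ on $L+\ep A$ and $U'$ on $\Lambda+2\ep A$ over $X_{j+1}$. Let $Z$ be the union of their polar sets and the singular set of $\F$. It is a proper analytic subset of $X_{j+1}$. Near $\overline{X_j}$ there is a function $\beta\leq0$, equal to $-\infty$ exactly on $Z$, such that $\vp_A+\beta$ is psh. It is obtained by gluing logarithms of local equations of $Z$ and multiplying by a small constant \cite[Lemma 2.1]{DP}.

We apply Proposition \ref{key} on $X_j$ to the bundle $L+3\ep A$, with the twist, obstacle and open set
\[
\vp_j=\vp'+2\ep\vp_A,\qquad S=U'+\ep\vp_A-\log(j-\rho),\qquad\Omega=X_j\setminus Z.
\]
Let $\Phi_j$ be the resulting weight on $\Lambda+3\ep A$.

Let $u$ be a dominated subsolution on a leaf $M$. By (\ref{dom}), $M\cap Z\cap X_j$ is contained in $\{u=-\infty\}\cup\{\vp_L=-\infty\}$. So it has measure zero in $M$. For $0<\delta\leq\ep$, put
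\[
v=u+3\ep\vp_A+\delta\beta
\]
on each component of $M\cap X_j$. Then $v-\vp_j\leq u-\vp_L$ and $\ddb v\geq\ddb u+2\ep\omega$. So condition (i) holds. By (\ref{dom}),
\[
v-S\leq\mathrm{const}+\delta\beta+\log(j-\rho),
\]
so condition (ii) holds. Hence $v\leq\Phi_j$ on $M\cap\Omega$. Letting $\delta\to0$, we get
\begin{equation}\label{low}
u\leq\Phi_j-3\ep\vp_A
\end{equation}
almost everywhere on $M\cap X_j$. Since $u+3\ep\vp_A$ and $\Phi_j$ are psh on $M$, it holds everywhere on $M\cap X_j$.

Now let $j\to\infty$. The weights $\vp_j-3\ep\vp_A$ tend to $\vp_L$ in $L^1_{loc}$, and so are locally uniformly bounded above. By Lemmas \ref{schwarz} and \ref{restr}, the weights $\Phi_j-3\ep\vp_A$ are locally uniformly bounded above on $X^\circ$. By (\ref{low}), no subsequence tends to $-\infty$. So a subsequence converges in $L^1_{loc}(X^\circ)$ to a psh weight $\Phi$ on $\Lambda$.

The inequality (\ref{S}) passes to the limit, and Lemma \ref{restr} gives (1). Hartogs' lemma and (\ref{low}) give (2). \qed

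\subsection{Proof of Theorem \ref{fib}}

{\em Step 1. Smooth projective families over a ball.} Here $X$ is admissible, and we take $\F=T_{X/Y}$. By Grauert's base change theorem and Cartan's theorem B, there is a null set of $Y$ outside which every section on $X_y$ of every line bundle $k\Lambda+bA$ extends to $X$. Fix $y$ outside this set, and let $u$ be a subsolution on $X_y$.

For divisible $k$, Lemma \ref{point} gives finitely many sections of $K_{X_y}+k\Lambda+2rA$ whose squared norms add up to at least $c_re^{ku+2r\vp_A+\nu}$. Multiply them by generators of $b'A-K_{X_y}$, for a fixed large $b'$, and put $b=2r+b'$. After scaling we obtain sections $\sigma_i$ of $k\Lambda+bA$ on $X_y$ with
\[
\sum|\sigma_i|^2\geq e^{ku+b\vp_A}.
\]
Extend them to sections $\tilde\sigma_i$ on $X$. For $k\geq b/\ep$, the weight $\frac1k\log\sum|\tilde\sigma_i|^2+(\ep-\frac bk)\vp_A$ is psh and is at least $u+\ep\vp_A$ on $X_y$. So $u$ is dominated, and Theorem \ref{crit} gives the assertion.

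\medskip\noindent{\em Step 2. Reduction to Step 1.} Let $\Sigma\subset Y$ be a null set outside which $f$ is smooth and all the sheaves $f_*\mathcal O(k(K_{X/Y}+L))$ commute with base change. If no fiber over $Y\setminus\Sigma$ has a subsolution, we take $\Phi\equiv-\infty$.

Otherwise $K_{X_y}+L$ is big for some $y\notin\Sigma$. Indeed, on a compact complex manifold, a line bundle is big if it has a psh weight whose curvature $T$ satisfies $\int T_{abc}^r>0$ \cite{Po}. For some $k$, the relative system of $k(K_{X/Y}+L)$ therefore defines a generically finite meromorphic map over $Y$. We apply Stein factorization, Hironaka's Chow lemma \cite{Hi} and resolution of singularities. Each point of $Y$ then has a neighborhood $Y'$ and a modification $X'\to f^{-1}(Y')$, with $X'$ smooth and projective over $Y'$.

Outside a proper analytic subset of $Y'$, both families are smooth and $X'_y\to X_y$ is a modification. Subsolutions on $X'_y$ and on $X_y$ correspond to each other. In one direction one pulls back and adds the logarithm of the squared Jacobian. In the other, one extends across a set of codimension $2$.

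Apply Step 1 over small balls. The resulting weights agree almost everywhere on overlaps, and so they glue. We obtain a weight $\Phi$ outside a proper analytic subset of $f^{-1}(Y')$. It is psh or identically $-\infty$, and equals the canonical potential on almost every fiber.

\medskip\noindent{\em Step 3. Extension.} Let $\F$ be the foliation defined by $f$ on all of $X$. By Lemma \ref{schwarz}, $\Phi$ is bounded above, as a weight on $K_\F+L$, on compact subsets of every flow box of $\F$. This includes the boxes which meet singular fibers. So $\Phi$ extends to $X^\circ$, and then to $X$. On almost every fiber it still equals the canonical potential, because two psh weights which agree almost everywhere are equal. The weights obtained for different $Y'$ glue for the same reason.

Finally $K_{X/Y}=K_\F+R$, where $R$ is the effective divisor along which $f^*K_Y\to\det(T_X/\F)^*$ vanishes. Hence $\Phi+\log|\sigma_R|^2$ is the required weight on $K_{X/Y}+L$. \qed

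\subsection{Proof of Theorem \ref{fol}}

{\em Case (a).} Fix $x\in X^\circ$, and let $\pi:W\to X$ and $t:W\to\C^q$ be as in Lemma \ref{tube}, with $X'=X$. The manifold $W$ is Stein, and so has an admissible embedding. We pull $\F$ and $(L,\vp_L)$ back to $W$.

Let $\tau$ be a regular value of $t$. Each component $M$ of $t^{-1}(\tau)$ is a leaf which is closed in $W$. A subsolution on $M$ is therefore bounded above on $M\cap Q$, for every compact $Q\subset W$. Every $\Q$-line bundle on $W$ has a smooth psh weight. Hence all subsolutions on $M$ are dominated. By Theorem \ref{crit}, there is a weight on $W$, psh or identically $-\infty$, which equals the canonical potential on every such $M$.

By Sard's theorem almost every $\tau$ is a regular value, and almost every leaf has trivial holonomy. So Lemma \ref{tube} shows that, for almost every plaque of a small flow box at $x$, the component $M$ containing it is isomorphic to the corresponding leaf of $X$. We have thus found $\Phi$ near $x$. These local weights agree almost everywhere on overlaps. They glue on $X^\circ$ and extend to $X$.

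\medskip\noindent{\em Case (b).} Cover $X$ by finitely many balls $B'_i\Subset B_i$. Case (a) gives weights $\Phi_i$ on $B_i$. They are psh or identically $-\infty$, also across the singular set of $\F$. Hence they are bounded above on $B_i'$.

For almost every leaf $M$, each $\Phi_i$ is the canonical potential on every leaf of $\F|_{B_i}$ contained in $M$. A subsolution $u$ on such an $M$ satisfies $u\leq\Phi_i$ on $M\cap B_i$. So $u$ is bounded above by a smooth weight on $\Lambda$. Since $\Lambda$ is nef, $\Lambda+\ep A$ has a smooth psh weight for every $\ep>0$. Thus $u$ is dominated, and Theorem \ref{crit} applies.

\medskip\noindent{\em Case (c).} Apply Lemma \ref{schwarz} in finitely many flow boxes. Since $\vp_L$ is locally bounded, every subsolution on every leaf satisfies $u-\vp_L\leq\nu+C$. So it suffices to prove the next lemma, which adapts the inductive construction of Siu \cite{Si}.

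\begin{lemma}\label{tower}
Let $\F$ be any foliation on an admissible manifold, and let $L$ be a line bundle. A subsolution $u$ on a leaf $M$ is dominated if it has bounded density, that is, if $u-\vp_L\leq\nu+C$ on $M$ for some constant $C$.
\end{lemma}
{\em Proof}. Put $w_0=2r\vp_A$ and $w_{k+1}=\log\K(w_k+\vp_L)$. Let $C'=C-\log c_r$. We show by induction that $w_k$ is a psh weight on $k\Lambda+2rA$, and that
\[
w_k\geq ku+2r\vp_A-kC'\quad\mbox{on }M.
\]
Assume this for $k$. By monotonicity and Lemma \ref{point}, on $M$ we have
\begin{align*}
w_{k+1}&\geq\log\K(ku+\vp_L+2r\vp_A)-kC'\\
&\geq ku+\vp_L+2r\vp_A+\nu+\log c_r-kC'\\
&\geq(k+1)u+2r\vp_A-(k+1)C'.
\end{align*}
In particular $w_{k+1}\not\equiv-\infty$, so it is psh by Theorem \ref{psh}. For $k\geq2r/\ep$, the weight $w_k/k+C'+(\ep-2r/k)\vp_A$ is psh on $\Lambda+\ep A$ and is at least $u+\ep\vp_A$ on $M$. \qed

This completes the proof of Theorem \ref{fol}.

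\medskip\noindent{\em Proof of Corollary \ref{pic}}. If $\Lambda$ is nef, we apply case (b). Otherwise $\Lambda+bA$ is numerically trivial for some rational $b>0$, and we apply case (b) to the twist $\vp_L+b\vp_A$. A psh weight on a numerically trivial bundle has zero curvature, so it is not a subsolution on any leaf. Hence almost every leaf has no subsolution for this twist. If $u$ were a subsolution for $\vp_L$, then $u+b\vp_A$ would be one for $\vp_L+b\vp_A$. So the conclusion holds with $\Phi\equiv-\infty$. \qed

\begin{thebibliography}{99}\small
\bibitem{BS} G. Barles and P. E. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, Asymptotic Anal. 4 (1991).
\bibitem{Ber} R. Berman, Relative K\"ahler-Ricci flows and their quantization, Anal. PDE 6 (2013).
\bibitem{BG} R. Berman and H. Guenancia, K\"ahler-Einstein metrics on stable varieties and log canonical pairs, Geom. Funct. Anal. 24 (2014).
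\bibitem{Be} B. Berndtsson, Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains, Ann. Inst. Fourier 56 (2006).
\bibitem{BP} B. Berndtsson and M. P\u{a}un, Bergman kernels and the pseudoeffectivity of relative canonical bundles, Duke Math. J. 145 (2008).
\bibitem{Bl} Z. B\l ocki, Suita conjecture and the Ohsawa-Takegoshi extension theorem, Invent. Math. 193 (2013).
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, Monge-Amp\`ere equations in big cohomology classes, Acta Math. 205 (2010).
\bibitem{Br1} M. Brunella, Subharmonic variation of the leafwise Poincar\'e metric, Invent. Math. 152 (2003).
\bibitem{Br2} M. Brunella, Uniformisation of foliations by curves, arXiv:0802.4432.
\bibitem{CGP} J. Cao, H. Guenancia and M. P\u{a}un, Variation of singular K\"ahler-Einstein metrics: positive Kodaira dimension, arXiv:1710.01825.
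\bibitem{CP} J. Cao and M. P\u{a}un, Remarks on relative canonical bundles and algebraicity criteria for foliations in K\"ahler context, arXiv:2502.02183.
\bibitem{Ce} U. Cegrell, On the Dirichlet problem for the complex Monge-Amp\`ere operator, Math. Z. 185 (1984).
\bibitem{Ch} Y.-J. Choi, Subharmonicity of the variations of K\"ahler-Einstein metrics on pseudoconvex domains, arXiv:1501.02416.
\bibitem{De1} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{De2} J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. 1 (1992).
\bibitem{DP} J.-P. Demailly and M. P\u{a}un, Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold, Ann. of Math. 159 (2004).
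\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, Viscosity solutions to degenerate complex Monge-Amp\`ere equations, Comm. Pure Appl. Math. 64 (2011).
\bibitem{GZ} Q. Guan and X. Zhou, A solution of an $L^2$ extension problem with an optimal estimate and applications, Ann. of Math. 181 (2015).
\bibitem{GLZ} V. Guedj, C. H. Lu and A. Zeriahi, Weak subsolutions to complex Monge-Amp\`ere equations, J. Math. Soc. Japan 71 (2019).
\bibitem{Gu} H. Guenancia, Families of conic K\"ahler-Einstein metrics, Math. Ann. 376 (2020).
\bibitem{Hi} H. Hironaka, Flattening theorem in complex-analytic geometry, Amer. J. Math. 97 (1975).
\bibitem{Il} Yu. S. Ilyashenko, Foliations by analytic curves, Mat. Sb. 88 (1972).
\bibitem{LPWZ} Y. Li, M. P\u{a}un, Z. Wang and X. Zhou, Psh variation of singular K\"ahler-Einstein metrics and invariance of plurigenera for smooth K\"ahler families, arXiv:2610.07826.
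\bibitem{LW} K. Liu and X. Wan, Invariance of logarithmic plurigenera and adjoint volumes in K\"ahler families, arXiv:2610.26519.
\bibitem{OT} T. Ohsawa and K. Takegoshi, On the extension of $L^2$ holomorphic functions, Math. Z. 195 (1987).
\bibitem{Pa} M. P\u{a}un, Relative adjoint transcendental classes and Albanese map of compact K\"ahler manifolds with nef Ricci curvature, Adv. Stud. Pure Math. 74 (2017).
\bibitem{Po} D. Popovici, Regularization of currents with mass control and singular Morse inequalities, J. Differential Geom. 80 (2008).
\bibitem{Ro} H. Rossi, On envelopes of holomorphy, Comm. Pure Appl. Math. 16 (1963).
\bibitem{Sch} G. Schumacher, Positivity of relative canonical bundles and applications, Invent. Math. 190 (2012).
\bibitem{Si} Y.-T. Siu, Invariance of plurigenera, Invent. Math. 134 (1998).
\bibitem{Ts} H. Tsuji, Ricci iterations and canonical K\"ahler-Einstein currents on log canonical pairs, arXiv preprint (2009), version of November 2012.
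\bibitem{Ts1} H. Tsuji, Dynamical construction of K\"ahler-Einstein metrics, Nagoya Math. J. 199 (2010).
\bibitem{Ts2} H. Tsuji, Dynamical construction of K\"ahler-Einstein metrics on bounded pseudoconvex domains, arXiv:1311.4038.
\end{thebibliography}
\end{document}
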